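# A third universality class for heat transport in anharmonic chains with conservative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anomalous heat conduction in oscillator chains is usually sorted into two universality classes, one for asymmetric and one for symmetric potentials. We prove that chains with energy- and momentum-conserving collisions have a third. At an inflection point of the adiabat, barring a further degeneracy, the Green–Kubo conductivity diverges as $N^{\alpha+o(1)}$ with $\alpha=(3-\sqrt5)/2=0.3819\ldots$, and the sound and heat peaks have the dynamical exponent $z=(1+\sqrt5)/2$. Anharmonicity, temperature and collision rate are fixed, and the noise acts on the momenta only. If the curvature $g$ of the adiabat is small but nonzero, the same exponents hold up to times $|g|^{-13.7}$. An open set of convex sextic potentials has a curve of states in this class.

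## 1 Introduction

In one-dimensional systems that conserve momentum, the heat conductivity is expected to grow as a power $N^\alpha$ of the length. Basile, Delfini, Lepri, Livi, Olla and Politi [1] measured $\alpha$ in Fermi–Pasta–Ulam chains perturbed by conservative collisions. Their data support two universality classes, and they left open whether the symmetry of the potential alone selects the class. We show that, for chains with these collisions, two classes are not enough.

We consider stretches $r_x$ and momenta $p_x$ on a ring of $N$ sites, with
$$\dot r_x=p_x-p_{x-1},\qquad \dot p_x=F_x\equiv V'(r_{x+1})-V'(r_x).\tag{1}$$
The potential $V$ is any polynomial of even degree with positive leading coefficient. At rate $\gamma>0$, each triplet $(p_{x-1},p_x,p_{x+1})$ is rotated about $(1,1,1)$ by a uniform random angle. This is the continuous-time version of the noise in [1]. If $\Pi_x$ is the average over this rotation, the generator is
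$$\mathcal L=\mathcal A+\gamma\sum_x(\Pi_x-1),\qquad \mathcal A=\sum_x\mathcal A_x,\qquad \mathcal A_x=p_xD_x+F_x\partial_{p_x},\tag{2}$$
with $D_x=\partial_{r_x}-\partial_{r_{x+1}}$.

Brackets denote averages in the product Gibbs state with weight $e^{-(e_x-\tau r_x)/T}$ per site. Here $e_x=p_x^2/2+V(r_x)$ and $\tau$ is the tension. We write $\tilde V=V'-\tau$.

### 1.1 Finite-size conductivity

The total energy current, with its convective part removed, is $J=-\sum_xp_x\tilde V(r_{x+1})$. We cut off the Green–Kubo integral at time $1/\lambda$:
$$\kappa_N(\lambda)=\frac1{NT^2}\int_0^\infty e^{-\lambda t}\langle J(t)J(0)\rangle\,dt.\tag{3}$$
The finite-size conductivity corresponds to $\lambda=1/N$. The energy carried by the collisions themselves only adds a constant [3].

### 1.2 Sound and heat peaks

The densities $(r_x,p_x,e_x)$ change under $\mathcal A$ by $j_{x-1}-j_x$, where $j_x=-(p_x,\,V'(r_{x+1}),\,p_xV'(r_{x+1}))$. Let $\tau(\ell,e)$ be the tension as a function of mean stretch and internal energy. At mean densities $(\ell,v,e)$ the average currents are $-(v,\tau,v\tau)$, with $\tau=\tau(\ell,e-v^2/2)$.

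The linearized Euler equations have velocities $\sigma c$, with $\sigma=0,\pm1$ and $c^2=\tau_\ell+\tau\tau_e>0$. Their normal modes are
$$u^0\propto e-\tau r,\qquad u^\pm\propto\tau_\ell r+\tau_ee\mp cp,$$
which we take centred and orthonormal [4]. With $\hat u^\sigma(k)=\sum_xe^{ikx}u^\sigma_x$, set
$$S_\sigma(k,\lambda)=\frac1N\,{\rm Re}\int_0^\infty e^{-(\lambda+i\sigma ck)t}\big\langle\hat u^\sigma(k,t)\,\overline{\hat u^\sigma(k,0)}\big\rangle\,dt.\tag{4}$$
This is the height of the peak of the structure factor at frequency resolution $\lambda$. A line width $|k|^z$ corresponds to $S_\sigma\sim(\lambda+|k|^z)^{-1}$.

## 2 Universality

Renormalization-group arguments give $\alpha=1/3$ [5], while even potentials show larger values. At weak noise, [1] finds about $1/3$ in the asymmetric case and $0.4$ in the symmetric one. The same dichotomy, $1/3$ against $2/5$ or $1/2$, organizes the recent review [2]. A thermodynamic criterion for it was proposed in [6].

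On the rigorous side, the noisy harmonic chain has $\alpha=1/2$, and $1/2$ is an upper bound for a class of anharmonic chains [3]. For an exponential interaction with a different noise, the exponent lies between $1/4$ and $1/2$ [7]. Equilibrium fluctuations have been analysed near the Euler scale [8] and for vanishing anharmonicity [9].

Nonlinear fluctuating hydrodynamics [4,10] relates the exponents to the couplings $G^\sigma_{\sigma'\sigma''}$. These are the second derivatives of the average current of $u^\sigma$ with respect to the means of $u^{\sigma'}$ and $u^{\sigma''}$. The theory predicts $z=1+1/z$ when no mode couples to its own square and each couples to the square of another [11,12]. See [13, Sect. 4.6] for the dynamical phase diagram of chains and [14] for recent work. The golden exponent and this mechanism are due to those heuristic studies. Our contribution is a proof for the microscopic chain. A golden value was also reported numerically for the purely quartic chain [15], a symmetric case which the result below does not cover.

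Let $s$ be the entropy and define
$$g=\Big(\frac{\partial^2\tau}{\partial\ell^2}\Big)_s,\qquad h=\tau_e^2\tau_{\ell\ell}-2\tau_\ell\tau_e\tau_{\ell e}+\tau_\ell^2\tau_{ee}.\tag{5}$$
In the variables $(\ell,v,e)$, the modes $\pm$ and $0$ point along $(1,\mp c,\tau)$ and $(-\tau_e,0,\tau_\ell)$. Also $g=\tau_{\ell\ell}+2\tau\tau_{\ell e}+\tau^2\tau_{ee}+c^2\tau_e$. Differentiating the currents twice along these directions gives, up to nonzero factors,
$$G^0_{00}=0,\quad G^0_{\pm\pm}\propto c^3,\quad G^\pm_{\pm\pm}\propto g,\quad G^\pm_{\mp\mp}\propto g-4c^2\tau_e,\quad G^\pm_{00}\propto h.\tag{6}$$
From now on $z=(1+\sqrt5)/2$ and $\alpha=1-1/z=(3-\sqrt5)/2$.

**Theorem.** *Fix $V$, $\gamma>0$, $\varepsilon>0$ and a compact set of states $(\tau,T)$ on which $(\tau_e,h)\neq(0,0)$. There is $\lambda_0>0$ with the following property. If $\lambda<\lambda_0$, $N\ge1/\lambda$, and a state of this set satisfies*
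$$|g|\le\lambda^{1-3/(2z)},\tag{7}$$
*then*
$$\lambda^{-\alpha+\varepsilon}\le\kappa_N(\lambda)\le\lambda^{-\alpha-\varepsilon}.\tag{8}$$
*Moreover, for all three modes and all $k\in(2\pi/N)\mathbb Z$ with $|k|\le\lambda^\varepsilon$,*
$$\frac{\lambda^{\varepsilon}}{\lambda+|k|^z}\le S_\sigma(k,\lambda)\le\frac{\lambda^{-\varepsilon}}{\lambda+|k|^z}.\tag{9}$$

For $g=0$ these are the asymptotic exponents. For small $g\ne0$, condition (7) allows times $1/\lambda$ up to $|g|^{-(7+3\sqrt5)}$.

**Such states exist.** Take $V=r^2/2+\beta U(r)$ with $\beta>0$ small and fixed, and let $U_\vartheta$ be $U$ convolved with a Gaussian of variance $\vartheta$. The thermodynamic functions are smooth up to $\beta=0$, locally in the state. At fixed $(\ell,s)$ one has $\partial_\beta e=\langle U\rangle$. With $\vartheta\propto e^s$ the temperature of the harmonic chain, this gives
$$e=\ell^2/2+\vartheta+\beta U_\vartheta(\ell)+O(\beta^2),$$
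and the expansion can be differentiated. Since $\partial_\vartheta U_\vartheta=U_\vartheta''/2$,
$$g=\beta U_\vartheta'''(\ell)+O(\beta^2),\qquad h=\tfrac14\beta U^{(5)}_\vartheta(\ell)+O(\beta^2).$$

For $U=r^6-30r^4$ the potential is uniformly convex when $\beta<1/1080$, and
$$U_\vartheta'''=120\,\ell\,(\ell^2+3\vartheta-6),\qquad U_\vartheta^{(5)}=720\,\ell .$$
For small $\beta$, the implicit function theorem yields a curve of states near $\tau=\sqrt{6-3T}$, $\frac12\le T\le\frac32$, on which $g=0$ and $h\neq0$. The curve persists for all nearby sextic potentials. Replacing $V$ by $V-\tau r$ turns each such state into an asymmetric chain at zero pressure. Its exponent is none of $1/3$, $2/5$ and $1/2$.

The proof studies the resolvent of $\mathcal L$, as in [16], where an iteration also determines a sharp exponent. Section 3 transfers the effect of the collisions to the stretches, by a quantitative counterpart of the exchangeability argument of [17]. Section 4 derives a mode-coupling hierarchy with controlled errors, in the spirit of the second-order Boltzmann–Gibbs principle [18]. Section 5 extracts the exponents.

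## 3 Local equilibrium from collisions

We treat (8) and (9) together. Let $(B,k_0,\omega)$ be either $(J,0,0)$ or $(\hat u^\sigma(k_0),k_0,\sigma ck_0)$, and put
$$\Psi=(\lambda+i\omega-\mathcal L)^{-1}B,\quad E=N+{\rm Re}\langle\bar B\Psi\rangle,\quad\nu=\sqrt{N/E},\quad K_0=\max(\lambda^{1/z},|k_0|).$$
Then $\nu^{-2}-1$ equals $T^2\kappa_N$ or $S_\sigma$. We must show that, up to arbitrarily small powers of $\lambda$, $\nu$ equals $K_0^{(z-1)/2}$ in the first case and $K_0^{z/2}$ in the second.

From now on $B$ and $\Psi$ are divided by $\sqrt E$. At finite $N$ the operator $\mathcal A$ is skew-adjoint and the collision operator is bounded. With $\mathcal D(H)=\sum_x\|H-\Pi_xH\|^2$ we therefore have
$${\rm Re}\langle\bar B\Psi\rangle=\lambda\|\Psi\|^2+\gamma\mathcal D(\Psi)=1-\nu^2,\qquad\|B\|\le C\nu\le C,\tag{10}$$
$$\langle\Psi(\mathcal A+i\omega)H\rangle=\langle BH\rangle+O\big(\lambda^{1/2}\|H\|+\mathcal D(H)^{1/2}\big).\tag{11}$$
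Constants do not depend on $N$, $\lambda$, $k_0$ or the state in the compact set. Auxiliary functions may depend on the state, with uniform bounds. We write $X\lesssim X'$ if $X\le C_\epsilon\lambda^{-\epsilon}X'$ for every $\epsilon>0$.

### 3.1 Gradients

Call a function of finitely many sites *regular* if it is smooth and all its derivatives grow at most polynomially. Its translate by $x$ is written $w(x)$. A *pattern* is a family of products
$$H_{\mathbf x}=w_1(x_1)\cdots w_n(x_n)$$
of centred regular functions, each carried by a given interval. It is indexed by those $\mathbf x$ for which the translated intervals are disjoint. The *size* of a family is the $\ell^2$ norm of the array $\langle\Psi H_{\mathbf x}\rangle$.

The average $\langle H_{\mathbf x}H_{\mathbf y}\rangle$ vanishes unless every factor of $H_{\mathbf y}$ overlaps a factor of $H_{\mathbf x}$. For each $\mathbf x$ this leaves boundedly many $\mathbf y$, so
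$$\Big\|\sum\zeta_{\mathbf x}H_{\mathbf x}\Big\|\le C\|\zeta\|_{\ell^2}.\tag{12}$$
This argument only requires each factor to depend on boundedly many sites, adjacent or not. A sum $H$ of functions of at most $m$ sites satisfies $\mathcal D(H)\le3m\|H\|^2$, by the orthogonal decomposition over sets of sites. By (10)–(12), every pattern has size $O(\lambda^{-1/2})$, and $(\mathcal A+i\omega)H_{\mathbf x}$ has size $O(1)$.

A factor is a *gradient* if it is a sum of functions, each odd under the exchange of two neighbouring stretches or two neighbouring momenta of its interval. Examples are $F_x$, and $w-w\circ\pi$ for any permutation $\pi$ of those stretches and of those momenta.

**Lemma 1.** *Every pattern containing a gradient has size $\lesssim1$.*

*Proof.* Suppose all such patterns have size $O(Y)$, where $Y=\lambda^{-\theta}$ and $0<\theta\le\frac12$. We improve this to $O(Y^{5/6})$. Iteration then proves the lemma.

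Let $L=\lceil Y^{2/3}\rceil$, and write $H\approx H'$ if $H-H'$ has size $O(L)$. By multiplying together factors that lie close to each other, we split any pattern into finitely many *separated* ones, whose intervals are at least 10 sites apart. Write a separated pattern as $wU$, with $w=w_1(x_1)$.

Call $y$ *free* if $x_1<y\le x_1+L$ and $y$ is at least 5 sites from all the intervals. All but $O(1)$ sites of this window are free. A bar denotes the average over free $y$. We use two facts.

(a) *If $W$ depends on boundedly many sites, at fixed offsets $O(L)$ from $x_1$ and disjoint from $U$, and is odd under an exchange $\pi$ of two of their momenta, then $WU\approx0$.* Indeed, $\langle\Psi WU\rangle=\frac12\langle(\Psi-\Psi\circ\pi)WU\rangle$, and the argument for (12) applies at fixed $x_1$. The exchange $\pi$ is a product of $O(L)$ nearest-neighbour exchanges, and $\Pi_x\Psi$ is symmetric in $p_x,p_{x+1}$. Hence $\sum_{x_1}\|\Psi-\Psi\circ\pi\|^2\le CL^2\mathcal D(\Psi)$.

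(b) *If $a(y)wU$ is a pattern containing a gradient, then $\bar a\,wU\approx0$.* By Cauchy–Schwarz in $y$, its size is $O(YL^{-1/2})=O(L)$.

*Step 1: the basic relation.* Let $w$ be regular, $x$ within one site of its interval, and $y$ free, both at fixed offsets from $x_1$. Let $w'=w\circ\pi$, where $\pi$ exchanges $p_x$ and $p_y$. The family $(\mathcal A+i\omega)[(w-w')U]$ has size $O(1)$. The operator $\mathcal A-\mathcal A_x-\mathcal A_y+i\omega$ commutes with $\pi$, so its contribution is $\approx0$ by (a). What remains is $U$ times
$$(\mathcal A_x+\mathcal A_y)(w-w')=p_xD_xw+F_x\partial_{p_x}w-p_xD_xw'-F_y\partial_{p_y}w'.$$
By (a) we may apply $\pi$ to the last two terms. Thus
$$\big[(p_x-p_y)D_xw+(F_x-F_y)\partial_{p_x}w\big]U\approx0.\tag{13}$$
The bound is uniform in the offset, so it survives averaging over free $y$. For regular $\Phi$ and $w$ we deduce
$$F_xU\approx F_yU,\qquad\bar F\Phi U\approx\langle\Phi\rangle F_xU,\qquad(\mathcal Aw)U\approx d(w)F_xU,\tag{14}$$
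where $d(w)=\sum_x\langle\partial_{p_x}w\rangle$. The first relation is (13) with $w=p_x$. The second follows from it and (b) applied to $\Phi-\langle\Phi\rangle$. For the third, sum (13) over $x$ and use $\sum_xD_xw=0$.

*Step 2: reduction to the force.* Gradients in the momenta are covered by (a). Let $w$ be odd under $r_x\leftrightarrow r_{x+1}$. By (a) we may exchange $p_x$ with a momentum just outside the interval, and so assume that $w$ does not depend on $p_x$.

Put $r_x=b+t$, $r_{x+1}=b-t$ and $W_b(t)=V(b+t)+V(b-t)$. The function
$$\Phi=-\frac1T\int_0^\infty w(b,t+t')\,e^{-[W_b(t+t')-W_b(t)]/T}dt'$$
solves the Stein equation $TD_x\Phi+F_x\Phi=w$. It is even in $t$, because $w$ is odd. It is regular, because $W_b'(t)\ge t/C-C$ for $t\ge0$, uniformly in $b$.

Applying (13) to $p_x\Phi$ gives
$$wU\approx\big[\bar F\Phi+\bar p\,p_xD_x\Phi-(p_x^2-T)D_x\Phi\big]U.$$
In the last term, (a) replaces $p_x^2$ by $\overline{p^2}$. Since $D_x\Phi$ is a gradient, (b) removes the last two terms. Hence $wU\approx\langle\Phi\rangle F_xU$.

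*Step 3: the force.* It remains to bound $F_{x_1}U$. By linearity we may assume that $w_2,\dots,w_m$ are single momenta and that $d(w_j)=0$ for $j>m$. Let
$$b_0(\mathbf x)=\Big\langle\Psi\prod_{i\le m}p_{x_i}\prod_{i>m}w_i(x_i)\Big\rangle .$$
For $1\le j\le m$, let $b_j$ be the same array with $p_{x_j}$ replaced by $\tilde V(r_{x_j})$. We must bound $\nabla_1b_1$, where $\nabla_i$ is the discrete gradient in $x_i$. By (a), (11) and (14), in $\ell^2$ norm on separated $\mathbf x$,
$$\nabla_ib_j=O(L)\quad(i\le m,\ i\ne j),\qquad\sum_{j=1}^m\nabla_jb_j+i\omega b_0=O(L).\tag{15}$$
All the $\nabla_ib_j$ are $O(Y)$. So is $\omega b_j$, since a common shift of all positions multiplies $b_j$ by $e^{ik_0}$.

Keep $x_{m+1},\dots,x_n$ separated. Extend the arrays to all $x_1,\dots,x_m$ by moving these, when necessary, a bounded distance to a separated position. Two products related by such moves differ by patterns containing a gradient, as one sees by permuting one cluster of factors at a time. The $O(Y)$ bounds therefore persist.

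Let $\mathsf M$ average over shifts of $(x_1,\dots,x_m)$ by $\{1,\dots,L\}^m$. For each $\mathbf x$, only a fraction $O(1/L)$ of the shifts bring some $x_i$, $i\le m$, within bounded distance of another position. By Cauchy–Schwarz they contribute $O(YL^{-1/2})=O(L)$. So (15) holds for the $\mathsf Mb_j$ on the extended domain.

The same argument, with the coordinates shifted one at a time by (14) and (a), gives $\nabla_1b_1-\nabla_1\mathsf Mb_1=O(L)$ on separated $\mathbf x$. Now pair the second relation of (15) with $\nabla_1\mathsf Mb_1$ and Fourier transform in $x_1,\dots,x_m$:
$$\|\nabla_1\mathsf Mb_1\|^2\le CYL+\sum_{j=2}^m\|\nabla_j\mathsf Mb_1\|\,\|\nabla_1\mathsf Mb_j\|+\|\omega\mathsf Mb_1\|\,\|\nabla_1\mathsf Mb_0\|\le CYL .$$
Since $(YL)^{1/2}=O(Y^{5/6})$, the proof is complete. ∎

### 3.2 Non-conserved observables

Let $\mathfrak F$ be the space of centred one-site functions that are finite sums of products $a(r)b(p)$, with $a$ regular and $b$ a polynomial. For $\varphi\in\mathfrak F^n$ and distinct $x_i$, set
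$$\Psi^\varphi(\mathbf x)=\langle\Psi\,\varphi_1(x_1)\cdots\varphi_n(x_n)\rangle .$$
If some $x_i$ coincide, define $\Psi^\varphi(\mathbf x)$ as the average over the tuples of distinct sites within distance $n$ of $\mathbf x$. Lemma 1 and (12) give
$$\lambda^{1/2}\|\Psi^\varphi\|+\|\nabla\Psi^\varphi\|\lesssim1.\tag{16}$$

Say that $\varphi\in\mathfrak F$ *splits* if there are finitely many $a_l,b_l\in\mathfrak F$ such that, for every $\varphi'\in\mathfrak F^{n}$,
$$\langle\varphi\rangle_\theta=\sum_l\langle a_l\rangle_\theta\langle b_l\rangle_\theta,\qquad\Big\|\Psi^{\varphi,\varphi'}(x,\mathbf x')-\sum_l\Psi^{a_l,b_l,\varphi'}(x,x,\mathbf x')\Big\|\lesssim1.\tag{17}$$
Here $\langle\cdot\rangle_\theta$ is the Gibbs state tilted by $e^{\theta\cdot u}$, for any small $\theta$.

**Lemma 2.** *Every $\varphi\in\mathfrak F$ orthogonal to the three $u^\sigma$ splits.*

*Proof.* The split functions form a vector space. It is orthogonal to the $u^\sigma$, because $\langle\varphi\rangle_\theta=O(\theta^2)$. It suffices to show that its codimension is at most three.

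A product $a(r)b(p)$ of two centred factors splits, by Lemma 1. Next apply (13) to a one-site function $w$, with $y$ at a bounded offset, so that the error is $O(1)$. Lemma 1 removes the term with $F_y$ and lets us move factors by bounded distances. We find that
$$p\,(\partial_rw-\langle\partial_rw\rangle)-\tilde V\,(\partial_pw-\langle\partial_pw\rangle)$$
splits, into the factors displayed. The first condition in (17) is the identity ${\rm Cov}_\theta(p,\partial_rw)={\rm Cov}_\theta(V',\partial_pw)$, which follows by integration by parts.

Take $w=(r-\langle r\rangle)H_n(p)$, with $H_n$ the monic Hermite polynomial for variance $T$ and $n\ge2$. Modulo products of centred factors, the expression is $pH_n-TH_n'=H_{n+1}$. So $H_3,H_4,\dots$ split.

Take $w=a(r)p$ with $a$ centred. In the same way, $Ta'-\tilde Va+\langle a'\rangle(p^2-T)$ splits. Every centred regular function of $r$ equals $Ta'-\tilde Va$ for some regular $a$, by direct integration as in Step 2. Centring $a$ changes this expression by a multiple of $\tilde V$. Hence $p$, $p^2-T$ and $\tilde V$ span $\mathfrak F$ modulo split functions. ∎

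## 4 The mode-coupling hierarchy

### 4.1 Reduction to the conserved fields

Let $\psi(\theta)=\log\langle e^{\theta\cdot u}\rangle$, and let $\rho_\theta=\prod_xe^{\theta_x\cdot u_x-\psi(\theta_x)}$ be the density of a local Gibbs state. For symmetric kernels $f_n$ of $n$ sites and $n$ mode labels, define the Wick polynomial (cf. [19])
$$P(f)=\sum_{n\ge1}\frac1{n!}\sum_{\mathbf y,\boldsymbol\sigma}f_n^{\boldsymbol\sigma}(\mathbf y)\,\partial_{\theta^{\sigma_1}_{y_1}}\cdots\partial_{\theta^{\sigma_n}_{y_n}}\rho_\theta\Big|_{\theta=0}.$$
At bounded degree, grouping the derivatives by site writes $P(f)$ as a combination of finitely many patterns with factors in $\mathfrak F$. In particular $\|P(f)\|\le C\|f\|$.

**Lemma 3.** *Given $\delta>0$ and $n_0$, there is $f$ of bounded degree and total wavenumber $k_0$ with $\lambda^{1/2}\|f\|+\|\nabla f\|\lesssim1$, such that $R=\Psi-P(f)$ satisfies $\|R^\varphi\|\lesssim\lambda^{-\delta}$ for all $\varphi\in\mathfrak F^n$, $n\le n_0$.*

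*Proof.* We may take $\delta<1$. Let $\Lambda=\lambda^\delta$ and $M=n_0+\lceil1/\delta\rceil$, and let $\chi$ be the projection on wavenumbers $|k_i|\le\Lambda$. We consider kernels $f=\chi f$ of degree at most $M$. Restricting such a kernel, or its gradient, to a set $x_i-x_j={\rm const}$ gains a factor $C\Lambda^{1/2}$ in $\ell^2$ norm.

For distinct $x_i$,
$$P(f)^\varphi(\mathbf x)=\sum_{m\ge n}\frac1{m!}\sum_{\pi,\boldsymbol\sigma}f_m^{\boldsymbol\sigma}(x_{\pi(1)},\dots,x_{\pi(m)})\prod_{l=1}^m\partial_{\theta^{\sigma_l}_{\pi(l)}}\prod_{i=1}^n\langle\varphi_i\rangle_{\theta_i}\Big|_{\theta=0},\tag{18}$$
where $\pi$ runs over the surjections of $\{1,\dots,m\}$ onto $\{1,\dots,n\}$. On the set where some $x_i$ coincide, the two sides differ by $O(\Lambda^{1/2}\|\nabla f\|)$.

If every $\varphi_i$ is one of the $u^\sigma$, the term $m=n$ is $f_n$, and the other terms are restrictions to diagonals. So the map $f\mapsto(\chi P(f)^{u,\dots,u})_{n\le M}$ is the identity plus $O(\Lambda^{1/2})$ in the norm $\lambda^{1/2}\|f\|+\|\nabla f\|$. It commutes with translations. By (16) we can therefore choose $f$, with the stated bound and wavenumber, so that $\chi R^{u,\dots,u}=0$ in all degrees up to $M$.

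By (18), $P(f)$ satisfies (16). It also satisfies the estimate in (17), since for the right side of (18) that difference vanishes by the Leibniz rule. Hence $R$ satisfies both estimates. In particular $\|(1-\chi)R^\varphi\|\lesssim\Lambda^{-1}$.

By Lemma 2 we may assume that each $\varphi_i$ either is conserved or splits. If all are conserved, then $\|R^\varphi\|\lesssim\Lambda^{-1}$. Otherwise we use (17) and decompose the longer kernels with $\chi$ and $1-\chi$:
$$\|R^\varphi\|\lesssim\Lambda^{-1}+\Lambda^{1/2}\sum_l\|R^{a_l,b_l,\varphi'}\|.$$
Iterating up to degree $M+1$ gives $\|R^\varphi\|\lesssim\Lambda^{-1}+\Lambda^{(M+1-n)/2}\lambda^{-1/2}\lesssim\lambda^{-\delta}$. ∎

### 4.2 Equations for the kernels

In Fourier space, $f$ is a function of configurations $\xi=((\sigma_1,k_1),\dots,(\sigma_n,k_n))$ with $\sum k_i=k_0$. Wavenumbers are taken modulo $2\pi$ in $(-\pi,\pi]$, and $\int dp$ means $N^{-1}\sum_p$. Put
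$$K(\xi)=\max(K_0,|k_1|,\dots,|k_n|),\qquad\Omega(\xi)=c\sum_i\sigma_ik_i-\omega .$$
Two operations change the degree:

- $\xi^\sigma_{ij}$ is obtained by merging entries $i$ and $j$ into $(\sigma,k_i+k_j)$.
- $\xi_p$ is obtained by splitting entry $i$ into $(\sigma',p)$ and $(\sigma'',k_i-p)$. We set $T_i^{\sigma'\sigma''}f(\xi)=\int f(\xi_p)\,dp$. Note that $K(\xi_p)\asymp\max(K(\xi),|p|)$.

For a positive weight $w(\xi)$, the notation $X=\mathcal O(w)$ means $\|X/w\|_{L^2}\lesssim\lambda^{-\delta}$. If $X=\mathcal O(w)$, then for any set $I=I(\xi)$,
$$\int_IX(\xi_p)\,dp=\mathcal O\Big(\Big[\int_Iw(\xi_p)^2dp\Big]^{1/2}\Big),\qquad X(\xi^\sigma_{ij})=\mathcal O\big(\max(K_0,|k_j|)^{1/2}w(\xi_{ij}^\sigma)\big).\tag{19}$$
The first rule is Cauchy–Schwarz. The second holds because $\int dk_j/\max(K_0,|k_j|)\le C\log(1/\lambda)$, and it is equally valid with $k_i$.

Lemma 3 gives $f=\mathcal O(K^{-1})$ in every degree. We define the splitting and merging terms
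$$\mathcal C(\xi)=\frac12\sum_{i,\sigma',\sigma''}\big[k_iG^{\sigma_i}_{\sigma'\sigma''}+\Gamma_{\sigma_i\sigma'\sigma''}\Omega(\xi)\big]T_i^{\sigma'\sigma''}f(\xi),$$
$$\mathcal M(\xi)=\sum_{i<j}\sum_\sigma(k_i+k_j)\,G^\sigma_{\sigma_i\sigma_j}f(\xi^\sigma_{ij}),$$
where $\Gamma_{\sigma\sigma'\sigma''}=\langle u^\sigma u^{\sigma'}u^{\sigma''}\rangle$. By (19), for $\frac12<a\le1$,
$$f=\mathcal O(K^{-a})\quad\Longrightarrow\quad T_if=\mathcal O(K^{1/2-a}),\qquad\mathcal C,\ \mathcal M=\mathcal O(K^{3/2-a}).\tag{20}$$

The source kernels are $\mathsf s_n=\partial_\theta^n\langle B\rho_\theta\rangle|_{\theta=0}$. Since $B$ is a sum of translates of a local function, with phases $e^{ik_0x}$,
$$\|K^{-(n-1)/2}\,\mathsf s_n\|\lesssim\nu.\tag{21}$$
For $B=J$ we have $\mathsf s_1=0$. For $B=\hat u^\sigma(k_0)$, the kernel $\mathsf s_1$ has norm $\nu$ and is concentrated at $\xi_0=(\sigma,k_0)$, where $\Omega=0$.

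**Lemma 4.** *In degrees $n<n_0$,*
$$\Omega f+\mathcal C+\mathcal M=i\mathsf s+\mathcal O(K^{z/2}),\qquad\Omega f=\mathcal O(K^{1/2}).\tag{22}$$

*Proof.* Use (11) with $H=P(\zeta)$, for a kernel $\zeta$ of degree $n$. Write the currents in the mode basis. Stationarity gives $\sum_x\nabla\theta_x\cdot\langle j_x\rho_\theta\rangle=0$, so
$$\mathcal A\rho_\theta=\rho_\theta\sum_x\nabla\theta_x\cdot\big(j_x-\langle j_x\rho_\theta\rangle\big).$$
Hence $\mathcal AP(\zeta)$ is a combination of patterns with at most $n+1$ factors in $\mathfrak F$ and coefficients of norm $O(\|\nabla\zeta\|)$.

Also $\mathcal D(P(\zeta))\le C\|\nabla\zeta\|^2$. To see this, let $\zeta^x$ be $\zeta$ with all arguments $x\pm1$ replaced by $x$. Then $\Pi_x$ leaves $P(\zeta^x)$ invariant, and $\sum_x\|\zeta-\zeta^x\|^2\le C\|\nabla\zeta\|^2$.

Since $\lambda^{1/2}\le K^{z/2}$, Lemma 3 now gives
$$\big|\langle P(\zeta)(\mathcal A-i\omega)P(f)\rangle+\langle BP(\zeta)\rangle\big|\lesssim\lambda^{-\delta}\|K^{z/2}\zeta\|.\tag{23}$$
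The first average is generated by
$$\langle\rho_{\theta'}(\mathcal A-i\omega)\rho_\theta\rangle=\big(Z(\theta,\theta')-i\omega\big)\exp\sum_x\big[\psi(\theta_x+\theta'_x)-\psi(\theta_x)-\psi(\theta'_x)\big],$$
where $Z(\theta,\theta')=\sum_x\nabla\theta_x\cdot\langle j_x\rho_{\theta+\theta'}\rangle=-Z(\theta',\theta)$.

Differentiation produces a finite sum over partitions of the arguments of $f$ and $\zeta$ into clusters. Each cluster contains arguments of both kernels, conserves wavenumber and has a bounded symbol. Either one cluster comes from $Z$, or there is a factor $\omega$.

Localize $\zeta$ and $f$ to dyadic scales $K$ and $K'$, of which there are $O(\log(1/\lambda))$. The factor from $Z$ is $O(\min(K,K'))$, because antisymmetry lets us put the gradient on either side. The same bound holds for $\omega$. Let $d=\sum(\text{cluster size}-2)$. Schur's test bounds the operator norm of the term by
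$$C\min(K,K')\max(K,K')^{d/2}.$$
For $d\ge2$ this is at most $CKK'$, so such terms contribute $\mathcal O(K)$. The same holds for the parts of the symbols with $d\le1$ that are of second order in the wavenumbers.

The terms with $d=0$ give $i\Omega f$. Those with $d=1$ contain one triple cluster, which links an entry $(\sigma,k)$ of a configuration $\xi'$ to a pair with labels $\sigma',\sigma''$. If this cluster comes from $Z$, its symbol is
$$ik\,\partial_{\theta^{\sigma'}}\partial_{\theta^{\sigma''}}\langle j^\sigma\rangle_\theta=ik\,(G^\sigma_{\sigma'\sigma''}+\sigma c\,\Gamma_{\sigma\sigma'\sigma''}).$$
Otherwise the total factor is $i\Gamma_{\sigma\sigma'\sigma''}(\Omega(\xi')-\sigma ck)$. The two add up to $i[kG^\sigma_{\sigma'\sigma''}+\Gamma_{\sigma\sigma'\sigma''}\Omega(\xi')]$.

With (23), this proves the first relation of (22), up to extra merging terms $\Gamma\,(\Omega f)(\xi^\sigma_{ij})$. These are $\mathcal O(K^{1/2})$ by (19). Then (20) and (21) give $\Omega f=\mathcal O(K^{1/2})$, a bound that is trivial at $\xi_0$. A second use of (19) shows that the extra terms are in fact $\mathcal O(K)$. ∎

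## 5 Self-consistent exponents

For $0<\eta\le(z-1)/2$, consider the three statements
$$f=\mathcal O(K^{-z/2-\eta}),\tag{24a}$$
$$\mathcal C=\mathcal O\big(K^{z/2-\eta}+|\Omega|K^{(1-z)/2-\eta}\big),\tag{24b}$$
$$\nu\lesssim\lambda^{-\delta}K_0^{(z-1)/2-\eta}.\tag{24c}$$
They hold for $\eta=(z-1)/2$, by $f=\mathcal O(K^{-1})$, (20) and $\nu\le1$. We show that they imply the same statements with $\eta'=\eta/z$.

Each round uses the previous one in a bounded number of additional degrees. Any fixed number of rounds is therefore possible if $n_0$ is large. We may assume that $K=K(\xi)$ is below a small constant, since otherwise the claims follow from (20). By (21) and (24c), $\mathsf s=\mathcal O(K^{z/2-\eta})$ in degrees $n\ge2$.

### 5.1 Decay of a mode into a pair

Fix an entry $i$ of $\xi$ and split it into two entries with the same label $\sigma'$. Set $q=K^{1/z}$ and $Q=\max(K,|p|)$. For $|p|\le q$ the frequency
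$$\Omega(\xi_p)=\Omega'\equiv\Omega(\xi)+c(\sigma'-\sigma_i)k_i$$
does not depend on $p$, and $|\Omega'|\le CK$.

Consider (22) at $\xi_p$. Merging the two new entries gives
$$X(\xi)=k_i\sum_\sigma G^\sigma_{\sigma'\sigma'}f(\xi^\sigma),$$
where $\xi^\sigma$ is $\xi$ with label $\sigma$ in entry $i$. Every other merging involves an old entry. Apply (19) with that entry, and use $f=\mathcal O(K^{-a})$ for $a=\min(1,z/2+\eta)$. These terms are then $\mathcal O(K^{1/2}Q^{1-z/2-\eta})$. The same weight dominates the second term of (24b). Hence
$$\Omega'f(\xi_p)+X(\xi)=\mathcal O\big(Q^{z/2-\eta}+K^{1/2}Q^{1-z/2-\eta}\big).$$

Integrate over $I\subset[-q,q]$. Since $K=q^z$ and $1+z=z^2<3$, the resulting weight is $q^{(1+z)/2-\eta}+q^{3/2-\eta}\le2K^{z/2-\eta'}$. Thus
$$\Omega'\int_If(\xi_p)\,dp+|I|\,X=\mathcal O(K^{z/2-\eta'})\qquad\text{for }I\subset[-q,q].\tag{25}$$
On the other hand, (24a) gives
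$$\Omega'\int_If(\xi_p)\,dp=\mathcal O(Kq^{(1-z)/2-\eta})=\mathcal O(K^{z/2-\eta'})\qquad\text{for }I\subset\{|p|\ge q/2\}.\tag{26}$$
Both estimates apply to $I=\{q/2\le|p|\le q\}$, which has measure $\asymp q$. This bounds $qX$. We then use (25) on $[-q,q]$ and (26) on its complement. The outcome is
$$qX=\mathcal O(K^{z/2-\eta'}),\qquad\Omega'\,T_i^{\sigma'\sigma'}f=\mathcal O(K^{z/2-\eta'}).\tag{27}$$

### 5.2 Improvement of the three bounds

*The amplitude.* If $K=\lambda^{1/z}$, then (24a) with $\eta'$ follows from $\|f\|\lesssim\lambda^{-1/2}$. Otherwise choose $i$ with $|k_i|\ge K/n$. Since $qK=K^z$, (27) gives
$$\sum_\sigma G^\sigma_{\sigma'\sigma'}f(\xi^\sigma)=\mathcal O(K^{-z/2-\eta'})\qquad\text{for every }\sigma'.$$
The three frequencies $\Omega(\xi^\sigma)$ are spaced by $c|k_i|$, so at most one has modulus below $c|k_i|/2$. For the other labels, (22) gives $f(\xi^\sigma)=\mathcal O(K^{-1/2})$. For the exceptional label $\sigma$, (6), (7) and $(\tau_e,h)\ne(0,0)$ provide a $\sigma'$ with $|G^\sigma_{\sigma'\sigma'}|\ge1/C$. This proves (24a) with $\eta'$. Put $a=z/2+\eta'$, so that $\frac34<a\le1$.

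*The splitting term.* By (20), $T_if=\mathcal O(K^{(1-z)/2-\eta'})$. This disposes of the part of $\mathcal C$ proportional to $\Omega$. The terms $k_iG^{\sigma_i}_{\sigma'\sigma''}T_i^{\sigma'\sigma''}f$ are of three kinds.

1. If $\sigma'=\sigma''\neq\sigma_i$, write $c(\sigma'-\sigma_i)k_i=\Omega'-\Omega$ and use (27).

2. If $\sigma'=\sigma''=\sigma_i$, then (6) and (7) give $|G^{\sigma_i}_{\sigma_i\sigma_i}|\le CK^{z-3/2}$. The term is therefore $\mathcal O(K^{z/2-\eta'})$.

3. Let $\sigma'\ne\sigma''$. Since $\eta-\eta'\le z-\frac32$, the source is $\mathcal O(K^{3/2-a})$ in degrees $n\ge2$. So (20) and (22) give $\Omega f=\mathcal O(K^{3/2-a})$, and hence
$$f=\mathcal O\big(K^{-a}(1+|\Omega|K^{-3/2})^{-1}\big).$$
Now $\Omega(\xi_p)$ is piecewise affine in $p$, with slope $c(\sigma'-\sigma'')\ne0$. On a dyadic range $K(\xi_p)\asymp Q$, the squared weight integrates to $O(Q^{3/2-2a})$. Here we use $1/N\le\lambda\le Q^{3/2}$. Summing over dyadic $Q\ge K$ gives $k_iT_if=\mathcal O(K^{7/4-a})$. This suffices, because $7/4>z$.

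Thus (24b) holds with $\eta'$.

*The source.* For $B=J$, consider the configurations $((+,p),(+,-p))$ with $|p|\le K_0$. On them $\Omega=0$ and $\mathcal M=0$, so (22) and the improved (24b) give $\mathsf s=\mathcal O(K_0^{z/2-\eta'})$. There $\mathsf s_2$ is proportional to $\langle p_0u_0^+\rangle\langle\tilde V(r_0)u_0^+\rangle\cos p$. Neither average vanishes, since a sound wave changes both velocity and tension. So $\mathsf s_2$ has norm $\asymp\nu K_0^{1/2}$ on this set.

For $B=\hat u^\sigma(k_0)$, apply the same argument at $\xi_0$. We obtain
$$\nu\lesssim\lambda^{-\delta}K_0^{b-\eta'},\qquad b=\begin{cases}(z-1)/2&\text{if }B=J,\\ z/2&\text{if }B=\hat u^\sigma(k_0).\end{cases}\tag{28}$$
In both cases (24c) holds with $\eta'$, and the induction is complete.

### 5.3 End of the proof

After finitely many rounds, (24a) and (28) hold in degrees one and two with $\eta$ as small as we wish. It remains to bound $\nu$ from below. By (10),
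$$1-\nu^2\le|\langle\bar BP(f)\rangle|+|\langle\bar BR\rangle|.$$
The last term is $\lesssim\nu\lambda^{-\delta}$, by Lemma 3. The first is a sum of scalar products of $\mathsf s_n$ with $f_n$. For $n\ge3$ we use (21) and $f=\mathcal O(K^{-1})$. For $n\le2$ we use (21) and (24a). This gives
$$1\lesssim\nu\,\lambda^{-\delta}K_0^{-b-\eta}.$$
Since $\delta$ and $\eta$ are arbitrary, this bound and (28) show that $\nu^{-2}=K_0^{-2b}\lambda^{o(1)}$.

For $B=J$ we have $K_0^{-2b}=\lambda^{-(z-1)/z}=\lambda^{-\alpha}$, which gives (8). For $B=\hat u^\sigma(k_0)$ we have $K_0^{-2b}\asymp(\lambda+|k_0|^z)^{-1}$. The condition $|k_0|\le\lambda^\varepsilon$ makes the 1 in $\nu^{-2}=1+S_\sigma$ negligible, which gives (9). ∎

The theorem determines exponents of equilibrium correlations for $\gamma>0$. It does not determine amplitudes or line shapes, and it does not treat the noiseless or the boundary-driven chain. Our example needs a potential of degree six, and we do not know whether the quartic Fermi–Pasta–Ulam family contains states of the third class.
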